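\documentclass[a4paper,10pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{tm}{Theorem}
\newtheorem{lm}[tm]{Lemma}
\newtheorem{prop}[tm]{Proposition}
\newtheorem{kor}[tm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[tm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\kk}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\s}{\mathfrak s}
\newcommand{\tk}{\mathfrak t}
\newcommand{\gh}{\hat{\mathfrak g}}
\newcommand{\nh}{\hat{\mathfrak n}}
\newcommand{\NN}{\mathcal N}
\newcommand{\WW}{\mathcal W}

\begin{document}

\title[Principal subspaces and Andrews--Gordon identities]{Characters of principal subspaces and Andrews--Gordon identities for Lie algebras of types $A_\ell$, $D_\ell$ and $E_\ell$}
\author{Claude}
\date{Autonomous unpublished manuscript}
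\subjclass[2020]{Primary 17B67; Secondary 11P84, 17B69.}
\keywords{affine Lie algebras, principal subspaces, character formulas, Nahm sums}

\begin{abstract}
For every simply laced simple Lie algebra we show that the principal subspace of the vacuum module of level $k$ has, up to a constant factor, the character of a Lepowsky--Wilson vacuum space of level $2k+1$. This gives identities of Andrews--Gordon type in all simply laced types, and even levels give identities of Bressoud type. We prove that the Nahm sums of the pairs of Dynkin diagrams $(X,T_k)$ and $(T_k,X)$ are modular for all $k$ and all $X$ of type $A$, $D$ or $E$.
\end{abstract}

\maketitle

\section{Introduction}

The Andrews--Gordon identities appear in the representation theory of $A_1^{(1)}$ in two ways. J.\,Lepowsky and R.L.\,Wilson in [LW], and A.\,Meurman and M.\,Primc in [MP], found them in the vacuum spaces of standard modules of level $2k+1$, where the product side comes from the Weyl--Kac formula. B.L.\,Feigin and A.\,Stoyanovsky in [FS] found the same series as characters of principal subspaces of standard modules of level $k$.

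The second construction has been developed much further. Fermionic character formulas for principal subspaces were obtained by G.\,Georgiev in type $A$ ([G]), by C.\,Calinescu, J.\,Lepowsky and A.\,Milas at level $1$ in types $A,D,E$ ([CalLM]), and by M.\,Butorac and S.\,Ko\v zi\'c at higher levels in types $D,E$ ([BK]). For the commutative Feigin--Stoyanovsky type subspaces, such formulas were given by G.\,Trup\v cevi\'c in [T]; see [J] for recent work. These formulas generalize the sum side of the identities. A second, modular side was found in type $A_{2n}$ ([FS], [S]), and was conjectured in type $A_{2n-1}$ by S.O.\,Warnaar and W.\,Zudilin ([WZ]; see also [BW]). H.\,Li and A.\,Milas in [LM] obtained product formulas at some admissible levels. To our knowledge, no modular formula valid at all levels has been available in types $D$ and $E$.

This question is part of a well-known conjecture on Nahm sums
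$$\sum_{m\in\Z_{\geq0}^r}\frac{q^{\frac12m^{t}Am}}{(q)_{m_1}\cdots(q)_{m_r}},\qquad (q)_m=(1-q)\cdots(1-q^m).$$
Let $X$ and $Y$ be Dynkin diagrams of type $A$, $D$, $E$ or $T$, where the tadpole $T_k$ has the Cartan matrix with inverse $(\min(s,s'))_{s,s'=1}^k$. The conjecture says that for $A=C(X)\otimes C(Y)^{-1}$ the sum is a modular function, up to a power of $q$ (cf. [KKMM], [N], [L], [SW]). If neither diagram is a tadpole, this is known when $Y$ is of type $A$ ([BKP]) and when $X$ is of type $A$ ([CF]). The character of the principal subspace of level $k$ is the Nahm sum of the pair $(X,T_k)$.

In this paper we show that the two constructions for $A_1^{(1)}$ agree for a reason that holds in every simply laced type. We obtain the modular side explicitly, and prove the conjecture for all pairs $(X,T_k)$ and $(T_k,X)$ with $X$ of type $A$, $D$ or $E$. The proof is uniform. We claim no priority in type $A$ or for particular pairs of small rank, and we do not treat pairs in which both diagrams are of type $D$ or $E$.

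Let $\g$ be a simple Lie algebra of type $X_\ell=A_\ell,D_\ell,E_\ell$ with Coxeter number $h$, and let $W(k\Lambda_0)$ be the principal subspace of the vacuum module of level $k$ for the affine Lie algebra $\gh$. Let $\gh^\theta$ be the affine Lie algebra twisted by the Chevalley involution $\theta$. Fix a standard $\gh^\theta$-module $L_1$ of level $1$, and let $L_{2k+1}$ be the standard module of level $2k+1$ with the same component of degree $0$. Our main result is the equality of graded dimensions
\begin{equation}\label{main}
\chi_{W(k\Lambda_0)}(q)=\chi_{L_{2k+1}}(q)/\chi_{L_1}(q).
\end{equation}
The Weyl--Kac formula turns it into identity \eqref{AG}, and Theorem \ref{AG_tm} shows that $q^{-k\ell h/24(h+2k+1)}\chi_{W(k\Lambda_0)}(q)$ is modular. The same proof covers even levels. For the pair $(T_k,X_\ell)$ the Nahm sum is a branching function of $L_{2k+1}$, which gives identity \eqref{dualAG}.

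The key observation is that $\gh^\theta$ is a subalgebra of $\gh$ on which the level doubles, and that it degenerates to the algebra generated by the positive root currents and a Heisenberg algebra. Thus $L_{2k+1}$ embeds in $L(k\Lambda_0)\otimes L_1$, which bounds its character from below. It also embeds in a product of $2k+1$ twisted modules of level $1$, which bounds the character from above. The two bounds coincide.

Several ingredients come from earlier work. The relations used for the upper bound are those of [LW] and [MP] for $A_1^{(1)}$, and quasi-particles were used in that case in [KoP]. The functional model is from [FS], and the projection used for the lower bound is from [G]. A different degeneration, from type $C$ to type $A$, was used in [S]. Subalgebras on which the level is multiplied were studied in [KW]. The idea of tensoring with $L(k\Lambda_0)$ was suggested by the Urod algebras of [BFL] and [ACF].

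Section \ref{def_sect} contains the definitions and the vertex operator constructions that we need. In Section \ref{XT_sect} we prove \eqref{main} and the resulting identities. In Section \ref{TX_sect} we treat the pairs $(T_k,X_\ell)$.

\section{Principal subspaces and twisted standard modules}
\label{def_sect}

Let $\g$ be a simple complex Lie algebra of type $A_\ell$, $D_\ell$ or $E_\ell$, with Cartan subalgebra $\h$. Normalize the invariant form so that roots have square length $2$, and use it to identify $\h$ with $\h^*$. Write $\alpha_i$ for the simple roots, $\omega_i$ for the fundamental weights, $C_{ij}=\langle\alpha_i,\alpha_j\rangle$, and $Q$, $P$, $P^+$ for the root lattice, the weight lattice and the dominant weights. Let $e_i,f_i$ be Chevalley generators. The $e_i$ generate a subalgebra $\n$ of dimension $N=\ell h/2$.

Let $\gh=\g\otimes\C[t,t^{-1}]\oplus\C c$, with
$$[x(m),y(n)]=[x,y](m+n)+m\langle x,y\rangle\delta_{m+n,0}\,c,$$
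and set $x(z)=\sum_n x(n)z^{-n}$ and $\nh=\n\otimes\C[t,t^{-1}]$. If $v$ is the highest weight vector of $L(k\Lambda_0)$, the \emph{principal subspace} is
$$W(k\Lambda_0)=U(\nh)\cdot v.$$

All our modules are graded, with $x(n)$ of degree $-n$. Their homogeneous components are finite-dimensional and their degrees are bounded below. The graded dimension of $M$ is denoted by $\chi_M(q)$, and inequalities between series are meant coefficientwise. By a \emph{functional} we mean an element of the graded dual. A \emph{modular function} is a function of $\tau$, $q=e^{2\pi\sqrt{-1}\tau}$, invariant under a congruence subgroup.

The direct sum of the standard $\gh$-modules of level $1$ is
$$V_P=S(\h\otimes t^{-1}\C[t^{-1}])\otimes\C[P],\qquad \deg e^\mu=|\mu|^2/2,$$
and $V_Q=L(\Lambda_0)$. For $u\in V_P$ there are intertwining operators $Y(u,z)$ on $V_P$ (see [DL]) such that
\begin{gather}
\label{comm}
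[x(m),Y(u,z)]=\sum_{j\geq0}\binom mj z^{m-j}\,Y(x(j)u,z),\\
\label{FK}
Y(e^\mu,z)=\exp\Big(\sum_{n>0}\frac{\mu(-n)}nz^n\Big)\exp\Big(-\sum_{n>0}\frac{\mu(n)}nz^{-n}\Big)e^\mu z^{\mu(0)}\epsilon_\mu .
\end{gather}
Here $\epsilon_\mu$ is a nonzero scalar on each $\h$-weight space, and $e_i(z)=zY(e^{\alpha_i},z)$.

Let $\theta$ be the involution of $\g$ which interchanges $e_i$ and $f_i$ and equals $-1$ on $\h$. Its eigenspaces $\kk$ and $\p$, for the eigenvalues $1$ and $-1$, have dimensions $N$ and $N+\ell$. Set
$$\gh^\theta=\bigoplus_{n\text{ even}}\kk\otimes t^n\oplus\bigoplus_{n\text{ odd}}\p\otimes t^n\oplus\C c\ \subset\ \gh .$$
This is an affine Lie algebra, of type $X_\ell^{(1)}$ if $\theta$ is inner and of type $X_\ell^{(2)}$ otherwise (cf. [K, Ch.\,8]). Its canonical central element is $2c$ and its dual Coxeter number is $h$. Integrable $\gh^\theta$-modules are direct sums of standard modules, and a standard module is determined by its level and by its component of lowest degree, which is an irreducible $\kk$-module.

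The module $V_P$ is integrable of level $2$ over $\gh^\theta$. Indeed, powers of a real root vector change the weight and the degree linearly, while a vector of weight $\mu$ has degree at least $|\mu|^2/2$.

The algebra $\gh^\theta$ contains the coefficients $X_i(n)$ of the series
$$X_i(z)=e_i(z)+f_i(-z),$$
and the Heisenberg algebra $\s=\s_-\oplus\C c\oplus\s_+$, where $\s_\pm$ is the sum of $\h\otimes t^{\pm n}$ over odd $n>0$. The \emph{vacuum space} of a module is the subspace killed by $\s_+$. For $\mu\in\h$ set
$$E^\pm(\mu,z)=\exp\Big(\mp2\sum_{n>0\text{ odd}}\frac{\mu(\pm n)}nz^{\mp n}\Big).$$

Let $\mathcal C$ be the semisimple algebra with generators $\gamma_1,\dots,\gamma_\ell$ and relations $\gamma_i^2=1$, $\gamma_i\gamma_j=(-1)^{C_{ij}}\gamma_j\gamma_i$. We use the twisted vertex operator construction ([FLM, Ch.\,7], [KP]): for every irreducible $\mathcal C$-module $\Sigma$, the space $F(\Sigma)=S(\s_-)\otimes\Sigma$ is a standard $\gh^\theta$-module of level $1$, on which $c=\frac12$ and
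\begin{equation}\label{twisted}
X_i(z)=\tfrac12E^-(\alpha_i,z)E^+(\alpha_i,z)\otimes\gamma_i .
\end{equation}
In particular, $X_i(0)=\frac12\gamma_i$ on the component $\Sigma$ of degree $0$.

Fix $\Sigma$. Let $K\geq1$ and $k=\lfloor K/2\rfloor$. For odd $K$ set $\Sigma_K=\Sigma$ and $F_K=F(\Sigma)$. For even $K$ let $\Sigma_K=F_K=\C$ be the trivial module. Define
\begin{equation}\label{LK}
L_K=U(\gh^\theta)\cdot(1\otimes\Sigma_K)\ \subset\ V=V_Q^{\otimes k}\otimes F_K .
\end{equation}
By complete reducibility, $L_K$ is the standard module of level $K$ whose component of degree $0$ is $\Sigma_K$.

\section{The case $(X_\ell,T_k)$}
\label{XT_sect}

\subsection{Relations}

Grade $\gh$ by the height of $\h$-weights. This induces an increasing filtration of $\gh^\theta$, with associated graded algebra $\nh\rtimes\s$. The symbol of $X_i(z)$ is $e_i(z)$. The associated graded algebra of $\kk$ is $\n$, so $\kk$ is generated by the elements $X_i(0)$.

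Filter $U(\gh^\theta)$ accordingly, and set $L_{\leq m}=U(\gh^\theta)_{\leq m}\Sigma_K\subset L_K$. Since the $e_i(n)$ generate $\nh$, the space $L_{\leq m}$ is obtained from $\Sigma_K$ by applying elements of $\s$ and at most $m$ elements $X_i(n)$. Let $\bar L=\bigoplus_mL_{\leq m}/L_{\leq m-1}$. This is a module over $\nh\rtimes\s$, and
\begin{equation}\label{Lbar}
\chi_{\bar L}=\chi_{L_K},\qquad \bar L=U(\s_-)U(\nh)\Sigma_K,\qquad \n[t]\Sigma_K=\s_+\Sigma_K=0 .
\end{equation}

\begin{lm}\label{rel_lm}
On $\bar L$ we have $e_i(z)^{k+1}=0$. If $K=2k$, then also
\begin{equation}\label{refl}
e_i(z)^k\,\Gamma_i=E^-(\alpha_i,z)\,e_i(-z)^k\,E^+(\alpha_i,z),
\end{equation}
where $\Gamma_i$ is an operator on $\bar L$ such that $\Gamma_ie_j(z)=(-1)^{C_{ij}}e_j(z)\Gamma_i$, and $\Gamma_i=(-1)^k$ on $\Sigma_K$.
\end{lm}

\begin{proof}
Make $\Sigma^*$ a $\mathcal C$-module by letting $\gamma_i$ act as minus its transpose. The canonical element $\iota\in\Sigma\otimes\Sigma^*$ is killed by every $X_i(0)$, hence by $\kk$, and $(\gamma_i\otimes\gamma_i)\iota=-\iota$. We may therefore identify $L_K$ with the submodule of
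$$\big(F(\Sigma)\otimes F(\Sigma^*)\big)^{\otimes k}\otimes F_K$$
generated by $\iota^{\otimes k}\otimes\Sigma_K$. This product has $K$ factors of level $1$. Let $X_{i,s}(z)$ and $\gamma_{i,s}$ act on the $s$-th factor, and set
$$X_i^{[a]}(z)=\sum_{\substack{J\subset\{1,\dots,K\}\\|J|=a}}\ \prod_{s\in J}X_{i,s}(z),\qquad \Gamma_i=\prod_{s=1}^K\gamma_{i,s}.$$
The involution $\Gamma_i$ commutes with $\s$, satisfies $\Gamma_iX_j(z)=(-1)^{C_{ij}}X_j(z)\Gamma_i$, and preserves $\iota^{\otimes k}\otimes\Sigma_K$. So it preserves each $L_{\leq m}$. For even $K$ it acts on the generator by $(-1)^k$.

By \eqref{twisted}, the product $X_{i,s}(z)X_{i,s}(w)$ is $(z-w)^2/(z+w)^2$ times a normally ordered product. Hence
$$\prod_{b<b'}(z_b+z_{b'})^2\,X_i(z_1)\cdots X_i(z_a)\Big|_{z_1=\dots=z_a=z}=a!\,(2z)^{a(a-1)}X_i^{[a]}(z).$$
It follows that the coefficients of $X_i^{[a]}(z)$ map $L_{\leq m}$ to $L_{\leq m+a}$, and that this series induces $e_i(z)^a/a!$ on $\bar L$.

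We have $E^\pm(\alpha_i,-z)=E^\pm(\alpha_i,z)^{-1}$. So on a single factor
$$E^-(\alpha_i,z)X_i(-z)E^+(\alpha_i,z)=\tfrac12\gamma_i,\qquad E^-(\alpha_i,z)E^+(\alpha_i,z)=2X_i(z)\gamma_i .$$
Multiplying over all factors, we get
$$E^-(\alpha_i,z)\,X_i^{[K-a]}(-z)\,E^+(\alpha_i,z)=2^{2a-K}X_i^{[a]}(z)\,\Gamma_i .$$
For $a=k+1$ the left hand side raises the filtration by at most $k$, which gives the first claim. For $K=2k$ and $a=k$ we obtain \eqref{refl}.
\end{proof}

\subsection{Character formula for $L_K$}

Let $\Omega$ be the space of functionals on $\bar L$ that vanish on $\s_-\bar L$. Since $c=K/2\neq0$, the $\s$-module $\bar L$ is a direct sum of Fock modules. Thus
\begin{equation}\label{omega}
\chi_{L_K}(q)=\chi_\Omega(q)/(q;q^2)_\infty^\ell ,
\end{equation}
and $\chi_\Omega$ is also the graded dimension of the vacuum space of $L_K$.

For $\phi\in\Omega$ consider the $\Sigma_K^*$-valued series
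$$\sigma\mapsto\phi\big(e_{i_1}(z_1)\cdots e_{i_n}(z_n)\sigma\big).$$
We call $i_a$ the \emph{color} of $z_a$. The series $e_i(z)$ and $e_j(w)$ commute unless $C_{ij}=-1$, and in that case they commute after multiplication by $z-w$. Let $D$ be the product of $z_a-z_b$ over all $a<b$ with $C_{i_ai_b}=-1$. After multiplication by $D$, any factor can be moved next to $\sigma$. By \eqref{Lbar}, our series is therefore an expansion of a rational function $f=g/D$, where $g$ is a polynomial divisible by $z_1\cdots z_n$. The function $f$ does not depend on the order of the factors, so it is symmetric in the variables of each color. If $\phi$ has degree $d$, so does $f$.

Suppose that $C_{ij}=-1$, that $x_1,x_2$ are variables of color $i$, and that $w$ has color $j$. The relation $[e_i(x_1),[e_i(x_2),e_j(w)]]=0$ gives $g\,\delta(w/x_1)\delta(w/x_2)=0$, where $\delta(x)=\sum_{n\in\Z}x^n$. Hence
\begin{equation}\label{serre}
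g=0\quad\text{for}\quad x_1=x_2=w .
\end{equation}

Let $\lambda=(\lambda^1,\dots,\lambda^\ell)$ be an $\ell$-tuple of partitions. List all its parts as $n_1,\dots,n_r$, where $n_a$ is a part of $\lambda^{i_a}$. Let $f_\lambda(\phi)$ be the rational function with expansion
$$\sigma\mapsto\phi\big(e_{i_1}(y_1)^{n_1}\cdots e_{i_r}(y_r)^{n_r}\sigma\big).$$
It is obtained from $f$ by setting a cluster of $n_a$ variables equal to $y_a$, for each $a$. We call $n_a$ the \emph{charge} of $y_a$. By \eqref{Lbar}, $\phi=0$ if all $f_\lambda(\phi)$ vanish. In a given degree only finitely many maps $f_\lambda$ are nonzero, since the filtration of each homogeneous component of $L_K$ is finite.

Order partitions lexicographically, and then order $\ell$-tuples lexicographically. Let $\Omega_\lambda$ consist of all $\phi$ with $f_\mu(\phi)=0$ for every $\mu>\lambda$. Then
\begin{equation}\label{gordon}
\chi_\Omega=\sum_\lambda\chi_{f_\lambda(\Omega_\lambda)} .
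\end{equation}
By Lemma \ref{rel_lm}, only those $\lambda$ whose parts are at most $k$ contribute. For such $\lambda$ set
$$G_\lambda=\prod_ay_a^{n_a}\prod_{a<b}(y_a-y_b)^{C_{i_ai_b}\min(n_a,n_b)} .$$
Let $\mathcal S_\lambda$ be the space of polynomials in $y_1,\dots,y_r$ that are symmetric in the variables of equal color and charge and, if $K$ is even, are even in each variable of charge $k$.

\begin{prop}\label{fun_prop}
If all parts of $\lambda$ are at most $k$, then $f_\lambda(\Omega_\lambda)=G_\lambda\mathcal S_\lambda\otimes\Sigma_K^*$.
\end{prop}

\begin{proof}
Let $\phi\in\Omega_\lambda$. The function $f_\lambda(\phi)$ is divisible by each $y_a^{n_a}$. Consider two clusters $a$ and $b$ with $n_a\geq n_b$.

Suppose that $C_{i_ai_b}=-1$. Let $x_1,\dots,x_{n_a}$ be the variables of cluster $a$, and let $w$ be a variable of cluster $b$. Expand $g$ in the differences $x_s-w$. By \eqref{serre}, every monomial contains at least $n_a-1$ of them. So after setting all $x_s=y_a$, the function $f$ has at most a simple pole at $w=y_a$. Hence $f_\lambda(\phi)$ has a pole of order at most $n_b$ at $y_a=y_b$.

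Suppose that $i_a=i_b$. Specialize all clusters except $b$, and let $w$ be a variable of cluster $b$. Setting $w=y_a$ gives $f_\mu(\phi)$, where $\mu$ is obtained by replacing the parts $n_a,n_b$ with $n_a+1,1,\dots,1$. Since $\mu>\lambda$, this function is zero. By symmetry, the derivative in $w$ at $w=y_a$ equals $\frac1{n_a+1}\partial_{y_a}f_\mu(\phi)$, which is zero as well. Hence $f_\lambda(\phi)$ has a zero of order at least $2n_b$ at $y_a=y_b$.

Therefore $f_\lambda(\phi)/G_\lambda$ is a polynomial, and it is symmetric in the variables of equal color and charge. Now let $K=2k$, and number the parts so that $n_1=k$. Write $y=y_1$ and $i=i_1$, and display only the dependence on $y$. We have $\phi\circ E^-(\alpha_i,y)=\phi$ and
$$E^+(\alpha_i,y)\,e_j(z)=\Big(\frac{y-z}{y+z}\Big)^{C_{ij}}e_j(z)\,E^+(\alpha_i,y).$$
So \eqref{refl} gives
$$f_\lambda(\phi)(y)=(-1)^k\prod_{b>1}\Big(\frac{y-y_b}{-y-y_b}\Big)^{C_{ii_b}n_b}f_\lambda(\phi)(-y)=\frac{G_\lambda(y)}{G_\lambda(-y)}\,f_\lambda(\phi)(-y).$$
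Thus $f_\lambda(\phi)/G_\lambda$ is even in $y$. This proves one inclusion.

For the other inclusion we use realization \eqref{LK}. Grade $V$ by the height of the $\h$-weight in $V_Q^{\otimes k}$. The algebra $\s$ preserves this grading, and $X_i(z)$ acts as
$$e_i(z)\otimes1+1\otimes X_i(z)+f_i(-z)\otimes1,$$
where the terms have heights $1$, $0$ and $-1$. Taking the component of height $m$ of a vector in $L_{\leq m}$ therefore defines a homomorphism of $\nh\rtimes\s$-modules
$$\pi:\bar L\to V,$$
where $\nh$ acts only on $V_Q^{\otimes k}$ and $\s$ acts diagonally.

Write $V=S\otimes\C[Q]^{\otimes k}\otimes\Sigma_K$. Here $S$ is the polynomial algebra in the elements $\alpha_i(-n)_s$, $n>0$, and $s$ is the number of the tensor factor. The value $s=k+1$ occurs only if $K$ and $n$ are odd. Identify a functional on $S$ with its value on
$$\exp\Big(\sum_{i,n,s}p_{i,n}^s\,\alpha_i(-n)_s/n\Big),$$
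which is a polynomial in the variables $p^s_{i,n}$. The functional vanishes on $\s_-S$ exactly when this polynomial is killed by $\sum_s\partial/\partial p^s_{i,n}$ for all $i$ and all odd $n$. This holds for every polynomial $u$ in the differences
\begin{equation}\label{diff}
p^s_{i,n}-p^{s+1}_{i,n},\qquad 1\leq s\leq k .
\end{equation}
In \eqref{diff} we put $p^{k+1}_{i,n}=0$ for even $n$, and for even $K$ we omit the differences with $s=k$ and odd $n$.

Set $\beta_s=\sum_{a:\,n_a\geq s}\alpha_{i_a}$. Let $\psi$ be the tensor product of such a functional $u$, of the coefficient of $e^{\beta_1}\otimes\dots\otimes e^{\beta_k}$, and of any $\sigma^*\in\Sigma_K^*$. Then $\phi=\psi\circ\pi$ lies in $\Omega$.

Since $e_i(y)^2=0$ on $V_Q$, the series $e_i(y)^n/n!$ acts on $V_Q^{\otimes k}$ as the sum over all ways to apply $e_i(y)$ to $n$ distinct factors. So $f_\mu(\phi)\neq0$ requires, for each $i$, a matrix of zeros and ones with row sums $\mu^i$ and with column sums the partition conjugate to $\lambda^i$. This forces $\mu^i\leq\lambda^i$ in the dominance order, and hence $\phi\in\Omega_\lambda$.

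For $\mu=\lambda$ the matrices are unique: cluster $a$ acts on the factors $1,\dots,n_a$. By \eqref{FK}, $f_\lambda(\phi)$ is then a nonzero constant times $G_\lambda\,u\otimes\sigma^*$, where $u$ is evaluated at
$$p^s_{i,n}=\sum_{a:\ i_a=i,\ n_a\geq s}y_a^n .$$
The differences \eqref{diff} become the power sums of the variables of color $i$ and charge $s$, with only the even power sums present if $K$ is even and $s=k$. These generate $\mathcal S_\lambda$.
\end{proof}

Let $m_{is}$ be the number of parts of $\lambda^i$ equal to $s$. The degree of $G_\lambda$ is $\frac12\sum C_{ij}\min(s,s')m_{is}m_{js'}$. Put $\varepsilon=1$ for odd $K$ and $\varepsilon=2$ for even $K$. Define $\NN_1=1$ and, for $K\geq2$,
\begin{equation}\label{nahm}
\NN_K(q)=\sum_{(m_{is})\in\Z_{\geq0}^{\ell\times k}}\frac{q^{\frac12\sum_{i,j,s,s'}C_{ij}\min(s,s')\,m_{is}m_{js'}}}{\prod_{i=1}^\ell(q)_{m_{i1}}\cdots(q)_{m_{i,k-1}}(q^\varepsilon;q^\varepsilon)_{m_{ik}}} .
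\end{equation}
Thus $\NN_{2k+1}$ is the Nahm sum of the pair $(X_\ell,T_k)$. Formulas \eqref{omega} and \eqref{gordon} and Proposition \ref{fun_prop} give the following character formula.

\begin{tm}\label{ferm_tm}
For every $K\geq1$,
$$\chi_{L_K}(q)=\dim\Sigma_K\cdot\frac{\NN_K(q)}{(q;q^2)^\ell_\infty}.$$
\end{tm}

\begin{kor}\label{basis_kor}
We have $\chi_{W(k\Lambda_0)}=\NN_{2k+1}=\chi_{L_{2k+1}}/\chi_{L_1}$. If a set of vectors $e_{i_1}(n_1)\cdots e_{i_r}(n_r)v$ is a basis of $W(k\Lambda_0)$, then the corresponding vectors $X_{i_1}(n_1)\cdots X_{i_r}(n_r)\sigma$, with $\sigma$ in a basis of $\Sigma$, form a basis of $L_{2k+1}$ over $U(\s_-)$.
\end{kor}

\begin{proof}
Let $K=2k+1$. By the proof of Proposition \ref{fun_prop} and induction on $\lambda$, every element of $\Omega$ is the pullback of a functional on $V/\s_-V$. So $\pi$ is injective modulo $\s_-$. Both $\bar L$ and $V$ are sums of Fock modules, hence $\pi$ is injective. Its image is $U(\s_-)(W(k\Lambda_0)\otimes\Sigma)$. Since $V$ is a free $U(\s_-)$-module on $V_Q^{\otimes k}\otimes\Sigma$, this image is free on $W(k\Lambda_0)\otimes\Sigma$. Both claims follow.
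\end{proof}

\subsection{Identities of Andrews--Gordon and Bressoud type}
\label{theta_sect}

Fix a Cartan subalgebra $\tk$ of $\kk$ and positive roots $R_\kk^+$, with half-sum $\rho_\kk$ and Weyl group $W_\kk$. The form on $\tk^*$ is the one induced by the form of $\g$. For $p>0$, let $\WW_p$ be the group of affine isometries of $\tk^*_{\mathbb R}$ generated by the reflections in the hyperplanes
$$\langle\,\cdot\,,\beta\rangle=np/2,$$
where $\beta$ is a nonzero $\tk$-weight of $\kk$ and $n$ is even, or $\beta$ is a nonzero $\tk$-weight of $\p$ and $n$ is odd. This is the Weyl group of $\gh^\theta$ acting at level $p$. Its translations form a lattice of full rank and have finite index in it.

Consider a standard module $L$ of level $K$ whose lowest component has degree $0$ and highest weight $\xi-\rho_\kk$. Put $p=K+h$. Then $\xi$ lies in the open fundamental alcove of $\WW_p$, and the Weyl--Kac formula ([K, Ch.\,10]) reads
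\begin{equation}\label{WK}
\Delta\cdot\operatorname{ch}L=\sum_{w\in\WW_p}\det(w)\,e^{w\xi}\,q^{(|w\xi|^2-|\xi|^2)/p},
\end{equation}
where
$$\Delta=e^{\rho_\kk}\prod_{\beta\in R^+_\kk}(1-e^{-\beta})\prod_{n\geq1}\prod_\beta(1-q^ne^\beta).$$
The last product runs over the weights of $\kk$ for even $n$ and over the weights of $\p$ for odd $n$, with multiplicities. Under $e^\beta\mapsto1$ the double product becomes
$$(q^2;q^2)_\infty^N(q;q^2)_\infty^{N+\ell}=(q)_\infty^N(q;q^2)^\ell_\infty .$$

\begin{tm}\label{AG_tm}
Let $p=K+h$, and let $\xi-\rho_\kk$ be the highest weight of $\Sigma_K$. Then
\begin{equation}\label{AG}
\NN_K(q)=\frac1{|W_\kk|\,(q)_\infty^N}\sum_{w\in\WW_p}\det(w)\prod_{\beta\in R_\kk^+}\frac{\langle w\xi,\beta\rangle}{\langle\xi,\beta\rangle}\ q^{(|w\xi|^2-|\xi|^2)/p},
\end{equation}
and $q^{|\xi|^2/p-N/24}\NN_K(q)$ is a modular function. In particular,
$$q^{-\frac{k\ell h}{24(h+2k+1)}}\,\chi_{W(k\Lambda_0)}(q)$$
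is a modular function.
\end{tm}

\begin{proof}
Specialize \eqref{WK} by Weyl's dimension formula for $\kk$, and compare with Theorem \ref{ferm_tm}. This gives \eqref{AG}.

The polynomial $\prod_{\beta\in R^+_\kk}\langle\,\cdot\,,\beta\rangle$ is harmonic. So the sum in \eqref{AG}, multiplied by $q^{|\xi|^2/p}$, is a finite linear combination of theta series of rational lattice cosets with a harmonic coefficient. These are modular forms for a congruence subgroup ([Sh, \S2]), of weight $\frac12\dim\tk+|R^+_\kk|=N/2$. The denominator $q^{N/24}(q)_\infty^N$ is the $N$-th power of Dedekind's function and has the same weight. This proves modularity.

For $K=1$ we conclude that $q^{|\xi|^2/(h+1)-N/24}$ is modular. Therefore, for every $\Sigma$ and every odd $K$,
\begin{equation}\label{strange}
|\xi|^2=N(h+1)/24,\qquad \frac{|\xi|^2}p-\frac N{24}=-\frac{k\ell h}{24p}.
\end{equation}
The last claim now follows from Corollary \ref{basis_kor}.
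\end{proof}

\begin{rem}
For $A_1$ the right hand side of \eqref{AG} is $\sum_j(-1)^jq^{(pj^2+j)/2}/(q)_\infty$ for odd $K$, and $\sum_j(-1)^jq^{pj^2/2}/(q)_\infty$ for even $K$. By the triple product identity, we recover the identities of Andrews--Gordon and Bressoud without linear terms.

For $E_8$ we have $\kk=\mathfrak{so}_{16}$, and $\Sigma$ is its vector representation. Realize $Q$ in $\mathbb R^8$ as usual, and set $p=2k+31$, $\xi=(8,6,5,4,3,2,1,0)$ and $\xi_0=(p,0,\dots,0)$. Then
$$\chi_{W(k\Lambda_0)}(q)=\frac1{2^7\,8!\,(q)_\infty^{120}}\sum_{w\in W(E_8)}\sum_{\gamma\in Q}\det(w)\prod_{a<b}\frac{\zeta_a^2-\zeta_b^2}{\xi_a^2-\xi_b^2}\ q^{(|\zeta|^2-155)/p},$$
where $\zeta=\xi_0+w(\xi-\xi_0)+p\gamma$ and $1\leq a<b\leq8$. For $k=1$ this is
$$(1-5720q^2+\cdots)/(q)_\infty^{120}=1+120q+1660q^2+\cdots.$$
In \eqref{nahm} the coefficient of $q^2$ is $945+715$, where $945$ counts the vectors of square length $4$ in the positive cone of $Q$, and $715$ is the sum of the sizes of the supports of the positive roots.
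\end{rem}

\section{The case $(T_k,X_\ell)$}
\label{TX_sect}

From now on $\lambda$, $\mu$ and $\nu$ denote weights, and $k\geq1$. For $\lambda\in P^+$ set $(q)_\lambda=\prod_i(q)_{\langle\lambda,\alpha_i\rangle}$. The Nahm sum of the pair $(T_k,X_\ell)$ is
$$\NN^\vee_k(q)=\sum_{\lambda_1,\dots,\lambda_k\in P^+}\ \prod_{s=1}^k\frac{q^{|\lambda_s-\lambda_{s-1}|^2/2}}{(q)_{\lambda_s}},\qquad\lambda_0=0 .$$
Let $\mathbf F=\bigoplus F(\Sigma')$, where $\Sigma'$ runs over the isomorphism classes of irreducible $\mathcal C$-modules, and let $\mathbf F_0=\bigoplus\Sigma'$. Denote by $B$ the space of $\kk$-homomorphisms
$$\Psi:\Sigma\to V_P^{\otimes k}\otimes\mathbf F$$
whose image is killed by all $x(n)\in\gh^\theta$ with $n>0$. By complete reducibility, $B$ is the multiplicity space of $L_{2k+1}$ in $V_P^{\otimes k}\otimes\mathbf F$. We will show that $\chi_B=\NN_k^\vee$.

\subsection{Leading components}

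Fix a total order on $P$ which is compatible with addition and in which all $\alpha_i>0$. For a $\gh$-module $M$, let $M^+_\nu$ be the space of vectors of $\h$-weight $\nu$ killed by $\n[t]$. If $M$ is integrable, this space is zero unless $\nu\in P^+$. For a nonzero $u\in M\otimes M'$, write $u=\sum u_\lambda$ with $u_\lambda\in M_\lambda\otimes M'$. The nonzero $u_\lambda$ with the largest $\lambda$ is the \emph{leading component} of $u$.

\begin{lm}\label{lead_lm}
Let $M=V_P^{\otimes s}$, $s\geq0$, and $\nu\in P^+$. The leading components of vectors of $(M\otimes V_P)^+_\nu$ that lie in $M_\lambda\otimes V_P$ span a space of graded dimension at most
$$\chi_{M^+_\lambda}(q)\,q^{|\nu-\lambda|^2/2}/(q)_\nu .$$
\end{lm}

\begin{proof}
Let $u_\lambda$ be the leading component of $u\in(M\otimes V_P)^+_\nu$. For $n\geq0$, the component of $e_i(n)u=0$ in $M_{\lambda+\alpha_i}\otimes V_P$ is $(e_i(n)\otimes1)u_\lambda$. Hence $u_\lambda\in M_\lambda^+\otimes(V_P)_{\nu-\lambda}$.

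The algebra $H=U(\h\otimes t\C[t])$ is the polynomial algebra in the coefficients $H_{i,n}$, $n>0$, of the series $\exp(-\sum_{n>0}\alpha_i(n)z^n/n)$. By Garland's identity (see [CP]),
$$e_i(1)^nf_i(0)^nu=(-1)^n(n!)^2H_{i,n}u .$$
So $u$ is killed by the ideal $I_\nu$ generated by all $H_{i,n}$ with $n>\langle\nu,\alpha_i\rangle$. Since $H$ preserves the weights of both factors, $u_\lambda$ is killed by $I_\nu$ too.

Let $\mathrm{pr}:M_\lambda^+\otimes(V_P)_{\nu-\lambda}\to M^+_\lambda$ be the coefficient of $e^{\nu-\lambda}$. A vector $u'$ of this tensor product is determined by the map $x\mapsto\mathrm{pr}(xu')$ from $H$ to $M^+_\lambda$. To see this, let $u''\neq0$ be the part of $u'$ of lowest degree in the second factor, say $|\nu-\lambda|^2/2+d$. For $x$ of degree $-d$ we have $\mathrm{pr}(xu')=\mathrm{pr}((1\otimes x)u'')$, and this is nonzero for some $x$.

Thus the span of the leading components embeds in $M_\lambda^+\otimes(H/I_\nu)^*$, with the degree lowered by $|\nu-\lambda|^2/2$. The graded dimension of $(H/I_\nu)^*$ is $1/(q)_\nu$.
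\end{proof}

\begin{lm}\label{upper_lm}
We have $\chi_B\leq\NN^\vee_k$.
\end{lm}

\begin{proof}
Let $M=V_P^{\otimes k}$. By Lemma \ref{lead_lm} and induction, $\sum_\nu\chi_{M^+_\nu}\leq\NN_k^\vee$.

Let $\Psi_\nu:\Sigma\to M_\nu\otimes\mathbf F$ be the leading component of a nonzero $\Psi\in B$. For $n\geq0$ we have $X_i(n)\Psi=\delta_{n,0}\Psi X_i(0)$. The component of this equation of weight $\nu+\alpha_i$ shows that $\Psi_\nu$ takes values in $M^+_\nu\otimes\mathbf F$. The algebra $\s_+$ kills $\Psi_\nu$, so the part of $\Psi_\nu$ of lowest degree in $\mathbf F$ is killed by $1\otimes\s_+$. Hence the projection of $\Psi_\nu$ to $M^+_\nu\otimes\operatorname{Hom}(\Sigma,\mathbf F_0)$ is nonzero.

The map $\Psi$ commutes with $\exp(\pi\sqrt{-1}X_i(0))$. This operator acts on $M_\nu$ by $(-1)^{\langle\nu,\alpha_i\rangle}$, and on $\Sigma$ and $\mathbf F_0$ by $\sqrt{-1}\gamma_i$. So the projection lies in
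$$M^+_\nu\otimes\{\eta:\Sigma\to\mathbf F_0\mid\eta\gamma_i=(-1)^{\langle\nu,\alpha_i\rangle}\gamma_i\eta\text{ for all }i\}.$$
By Schur's lemma the second factor is one-dimensional. Thus $\chi_B\leq\sum_\nu\chi_{M_\nu^+}$.
\end{proof}

\subsection{Character formula for $B$}

We need two known results. The first is the level $2$ identity of Cherednik and Feigin ([CF]): the space of $\g[t]$-invariants of $V_P\otimes V_P$ has graded dimension
\begin{equation}\label{CF}
\sum_{\lambda\in P^+}q^{|\lambda|^2}/(q)_\lambda .
\end{equation}
It comes from the expansion $\operatorname{ch}V_P=\sum_\lambda q^{|\lambda|^2/2}P_\lambda/(q)_\lambda$ in Macdonald polynomials at $t=0$, and from their orthogonality.

The invariants lie in $(V_P\otimes V_P)^+_0$, and \eqref{CF} is exactly the bound that Lemma \ref{lead_lm}, applied twice, gives for that space. So the bound is attained for every $\lambda$. Taking $\lambda=\omega_i$ and the lowest degree, we obtain a homogeneous vector $w_i\in V_P\otimes V_P$ such that
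\begin{equation}\label{wi}
\g[t]\,w_i=0,\quad\text{and the leading component of $w_i$ is }e^{\omega_i}\otimes e^{-\omega_i}.
\end{equation}

The second result is the existence of twisted intertwining operators. There are series $\mathcal Y(u,z)$ of operators on $\mathbf F$, linear in $u\in V_P$, that satisfy \eqref{comm} for all $x(m)\in\gh^\theta$. Their coefficients are homogeneous if $u$ is, and
\begin{equation}\label{tw}
\mathcal Y(e^\mu,z)=z^{-|\mu|^2/2}E^-(\mu,z)E^+(\mu,z)\otimes\eta_\mu ,
\end{equation}
where $\eta_\mu$ is an invertible operator on $\mathbf F_0$.

These operators are constructed in [ADL, \S5] in the variable $z^2$. There the twisted Jacobi identity gives
$$[x(m),\mathcal Y^{\rm tw}(u,z^2)]=\mathcal Y^{\rm tw}\big((x\otimes(z^2+t)^{m/2})u,z^2\big).$$
To pass to our variable, set $\mathcal Y(u,z)=\mathcal Y^{\rm tw}(R_zu,z^2)$. Here $R_z$ is the operator, of the form $(2z)^{L(0)}\exp(\sum_{j>0}a_jz^{-j}L(j))$, by which the Virasoro algebra implements the substitution $t\mapsto(z^2+t)^{1/2}-z$ on $\g[[t]]$ (see [FB, Ch.\,6]). It multiplies $e^\mu$ by $(2z)^{|\mu|^2/2}$, which gives \eqref{tw}.

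\begin{prop}\label{branch_prop}
We have $\chi_B=\NN^\vee_k$.
\end{prop}

\begin{proof}
Regard $\mathbf F$ as the factor number $k+1$ of $V_P^{\otimes k}\otimes\mathbf F$, and write $w_i=\sum u'\otimes u''$. Let $\Phi^s_i(z)$ act on the factors $s$ and $s+1$ as
$$\sum Y(u',z)\otimes Y(u'',z)\quad\text{for }s<k,\qquad\sum Y(u',z)\otimes\mathcal Y(u'',z)\quad\text{for }s=k .$$
By \eqref{comm} and \eqref{wi}, the coefficients of $\Phi_i^s(z)$ commute with $\gh^\theta$. So they act on $B$.

Grade $V_P^{\otimes k}\otimes\mathbf F$ by the weights of the first $k$ factors, and order $P^k$ lexicographically. The largest shift of weight produced by $\Phi^s_i(z)$ comes from the term $e^{\omega_i}\otimes e^{-\omega_i}$ of $w_i$, and from that term only.

Fix $\lambda_1,\dots,\lambda_k\in P^+$ and set $\mu_s=\lambda_s-\lambda_{s-1}$. Start from the element $\sigma\mapsto1\otimes\sigma$ of $B$. Apply to it $\langle\lambda_s,\alpha_i\rangle$ series $\Phi^s_i$ for each $i$ and $s$, in independent variables and in any fixed order. All weights that occur are at most $(\mu_1,\dots,\mu_k)$.

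Let $p^s_{i,n}$ be the $n$-th power sum of the variables used for $\Phi_i^s$, and let $p^0_{i,n}=0$. By \eqref{FK} and \eqref{tw}, the component of weight $(\mu_1,\dots,\mu_k)$ is a scalar series times
\begin{equation}\label{top}
\bigotimes_{s=1}^k\exp\Big(\sum_{i,n}\frac{p^s_{i,n}-p^{s-1}_{i,n}}n\,\omega_i(-n)\Big)e^{\mu_s}\otimes\exp\Big(-2\sum_{i,\ n\text{ odd}}\frac{p^k_{i,n}}n\,\omega_i(-n)\Big)\eta ,
\end{equation}
where $\eta:\Sigma\to\mathbf F_0$ is nonzero. The scalar series is a monomial times an invertible power series in the ratios of consecutive variables. So a functional kills all coefficients of this component if and only if it kills \eqref{top}.

The values of functionals on \eqref{top} are exactly the polynomials in the $p^s_{i,n}$, that is, all polynomials symmetric in each group of variables. Hence the coefficients of the component span a space of graded dimension
$$\prod_{s=1}^kq^{|\mu_s|^2/2}/(q)_{\lambda_s}.$$
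Its nonzero vectors are leading components of elements of $B$ for the lexicographic order. Different tuples $(\lambda_s)$ give different weights $(\mu_s)$, so $\chi_B\geq\NN^\vee_k$. Lemma \ref{upper_lm} gives the opposite inequality.
\end{proof}

\subsection{Dual identities}

We keep the notation of Subsection \ref{theta_sect}. The centralizer of $\tk$ in $\g$ is a $\theta$-stable Cartan subalgebra, and we identify it with $\h$ by an inner automorphism. Then $\tk$ is a rational subspace of $\h$. Let $\bar\mu$ be the orthogonal projection of $\mu\in P$ to it, and let $\xi_{\Sigma'}-\rho_\kk$ be the highest weight of $\Sigma'$.

\begin{tm}
For every $k\geq1$,
\begin{equation}\label{dualAG}
\NN^\vee_k(q)=\frac{q^{-N/24}}{(q)_\infty^{k\ell}}\sum_{\Sigma'}\sum_{w\in\WW_{h+1}}\det(w)\sum_{\mu_1,\dots,\mu_k}q^{\frac{|w\xi_{\Sigma'}|^2}{h+1}+\frac12\sum_s|\mu_s|^2},
\end{equation}
where the last sum runs over all $\mu_s\in P$ with $w\xi_{\Sigma'}+\bar\mu_1+\dots+\bar\mu_k=\xi_\Sigma$. Moreover,
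$$q^{-\frac{k\ell(2k+1)}{24(h+2k+1)}}\,\NN_k^\vee(q)$$
is a modular function.
\end{tm}

\begin{proof}
We compute the coefficient of $e^{\xi_\Sigma}$ in $\Delta\cdot\operatorname{ch}(V_P^{\otimes k}\otimes\mathbf F)$ in two ways. First decompose the module into standard modules of level $2k+1$ and apply \eqref{WK}. The open alcove meets each orbit at most once, and its points have trivial stabilizers, so the coefficient is $\chi_B$. Next apply \eqref{WK} to the summands of $\mathbf F$, and use \eqref{strange} and
$$\operatorname{ch}V_P=\sum_{\mu\in P}e^{\bar\mu}q^{|\mu|^2/2}/(q)_\infty^\ell .$$
This gives the right hand side of \eqref{dualAG}. The identity follows by Proposition \ref{branch_prop}.

Put $p=h+2k+1$. On the affine space $\zeta+\sum\bar\mu_s=\xi_\Sigma$, which has dimension $k\ell$, the positive definite form $|\zeta|^2/(h+1)+\frac12\sum|\mu_s|^2$ attains its minimum $|\xi_\Sigma|^2/p$ at a rational point. Split $\WW_{h+1}$ into cosets of its translation subgroup. Then the triple sum in \eqref{dualAG} becomes $q^{|\xi_\Sigma|^2/p}$ times a finite signed sum of theta series of rational lattice cosets of rank $k\ell$. These have weight $k\ell/2$, as does $q^{k\ell/24}(q)_\infty^{k\ell}$. So $q^a\NN^\vee_k(q)$ is a modular function, where, by \eqref{strange},
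$$a=\frac N{24}-\frac{|\xi_\Sigma|^2}p-\frac{k\ell}{24}=\frac{k\ell h}{24p}-\frac{k\ell}{24}=-\frac{k\ell(2k+1)}{24p}.\qedhere$$
\end{proof}

\end{document}
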